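\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}

\title{Spanning Tree Covers with Few Trees:\\ Breaking the $n^{1/k}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bartal, Fandina and Neiman \cite{BFN} showed that every weighted $n$-vertex graph has $k$ spanning trees such that each distance is preserved, up to a factor $\tilde O(n^{1/k})$, by one of them. Their covers are Ramsey covers, for which the exponent $1/k$ is optimal. It was recently found that a smaller exponent is possible if the trees may use edges that are not in the graph \cite{PPT}.

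In this paper we break the $n^{1/k}$ barrier for spanning trees. Every connected weighted graph has a cover by $k$ spanning trees with stretch $n^{O(\sqrt{\log k}/k^{3/2})}\log^{O(1)}n$. In particular, $o(\log^{2/3}n)$ spanning trees give polylogarithmic stretch, for which Ramsey covers need $\Omega(\log n/\log\log n)$ trees. For a single distance scale we obtain the exponent $O(\log k/k^2)$, which is tight up to the factor $\log k$. The main new tool is a pair of partitions into connected clusters of small diameter, such that any two nearby vertices share a cluster of one partition, or lie in equal or adjacent clusters of the other.
\end{abstract}

\section{Introduction}
Let $G$ be a connected graph with $n$ vertices and positive edge weights. A \emph{spanning tree cover} of $G$ with \emph{stretch} $\sigma$ is a collection of spanning trees such that for any two vertices $x,y$, some tree $T$ in the collection has $d_T(x,y)\le \sigma\, d_G(x,y)$. In a \emph{metric tree cover} the trees need not be subgraphs of $G$, and are only required to satisfy $d_T\ge d_G$.

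Tree covers transfer results from trees to other metrics, at a cost proportional to the number of trees. For example, the Euclidean spanners with hop-diameter $h$ and $O(n\alpha_h(n))$ edges, which Le, Milenkovi\'c and Solomon \cite{LMS} proved optimal for constant $h$, are obtained by shortcutting each tree of a cover \cite{ADMSS}. The same approach is used to navigate general metrics \cite{KLMS}. If paths must follow the links of a given network, as in routing, the trees have to be subgraphs. This leads to a basic question: how well can $k$ spanning trees approximate an arbitrary graph?

\subsection{Known upper bounds}
\paragraph{Spanning trees.}
A minimum spanning tree has stretch at most $n-1$. Using the Ramsey spanning trees of Abraham et al.\ \cite{ACEFN}, Bartal, Fandina and Neiman \cite{BFN} obtained stretch $\tilde O(n^{1/k})$ with $k$ trees. Their cover is a \emph{Ramsey cover}: each vertex has one tree that preserves all of its distances. See also \cite{ES} for almost-Ramsey covers and \cite{CCLST} for doubling graphs. To our knowledge, no exponent below $1/k$ was known for spanning trees of general graphs.

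\paragraph{Metric trees.}
Petruschka, Petruschka and Tzalik \cite{PPT} recently showed that a Ramsey cover with $m$ trees can be turned into a metric tree cover with $O(\sqrt m)$ trees. This gives stretch $n^{O(1/k^2)}\log n$ with $k$ trees, which need not be subgraphs.

\subsection{Known lower bounds}
Ramsey covers with $k$ trees require stretch $\Omega(n^{1/k})$ \cite{BFN}. Thus they need $\Omega(\log n/\log\log n)$ trees for polylogarithmic stretch. For unrestricted covers, graphs of high girth give stretch $\Omega(\log_k n)$ \cite{BFN}. Chen, Tan and Xu \cite{CTX} proved the bound $\Omega_k(n^{1/2^{k-1}})$, and Chen, Huang, Tan and Xu \cite{CHTX} improved the exponent to $\Omega(1/k^2)$. These bounds hold for metric trees, and hence for spanning trees.

\subsection{Our contribution}
We show that the exponent $1/k$ is not optimal for spanning trees.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $n,k\ge2$, every connected weighted graph on $n$ vertices has a spanning tree cover with at most $k$ trees and stretch at most
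\[
C\left(n^{\sqrt{\log k}/k^{3/2}}\,\log n\right)^{C}.
\]
\end{theorem}

\begin{corollary}
Every connected weighted graph has a spanning tree cover with stretch $\log^{O(1)}n$ and $O\big(\log^{2/3}n/(\log\log n)^{1/3}\big)$ trees.
\end{corollary}

For a single distance scale, we determine the exponent up to a factor $O(\log k)$.

\begin{theorem}\label{thm:one}
There is an absolute constant $C$ such that for all integers $n,k\ge 2$ and $r\ge1$, every connected unweighted graph on $n$ vertices has $k$ spanning trees with the following property. Any two vertices at distance at most $r$ are at distance at most $Cr\,(n^{(\log k)/k^2}\log n)^C$ in one of the trees. Conversely, for every $k$ and infinitely many $n$, this bound cannot be replaced by anything smaller than $(n^{1/(4k^2)}-1)/4$ when $r=1$.
\end{theorem}

The lower bound has the same order in the exponent as that of \cite{CHTX}; a short proof is included in Appendix~\ref{app:lower}. We do not optimize $C$, so Theorem~\ref{thm:main} improves the exponent $1/k$ once $k$ exceeds an absolute constant. The optimal exponent for all scales together remains open: it lies between $\Omega(k^{-2})$ and $\tilde O(k^{-3/2})$.

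\subsection{Proof overview}
Fix a parameter $s$ that is at least polylogarithmic, and write $n\approx s^N$. We aim at stretch $s^{O(1)}$. Ramsey covers achieve this with $O(N)$ trees, and we want about $N^{2/3}$.

\paragraph{Edges.}
The easiest case is when only adjacent pairs have to be served. We color the vertices with about $N$ colors, so that each color class splits into well-separated connected clusters, and we arrange the colors in about $\sqrt N$ rows. A vertex offers to join every color of its own row and one color of each other row. The endpoints of an edge then have an offer in common. This is the principle of grid quorum systems \cite{PW}, and the square-root saving parallels that of \cite{PPT}. We choose the offers so that the enlarged clusters stay connected and have small diameter.

\paragraph{One scale.}
For a pair at distance $r$, a common offer is not enough: every vertex of a connecting path would have to make it too. This difficulty does not arise for metric trees. We overcome it by contracting clusters so that nearby pairs \emph{become} edges. Clusters grow from random start times, and whenever two non-adjacent clusters approach each other, we join them by a short path, called a \emph{wire}. Wires use only unoccupied vertices, so they never disconnect a cluster. A wire may block other pairs. However, each pair of clusters receives at most one wire, so wires are locally sparse, and one extra forest serves all pairs near them. An ``adjacent or far'' principle also appears in the buffered cop decompositions of minor-free graphs \cite{CCLMST}. Our process applies to every graph.

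\paragraph{All scales.}
There can be about $N$ scales, so we cannot afford new trees for each. Suppose that balls around $x$ grow by a factor $s^D$ near the scale $d_G(x,y)$. The one-scale construction then needs only about $\sqrt D$ trees. Pairs with $D\le D_0$ are served at all scales at once by $D_0+1$ trees, using techniques from universal Steiner trees \cite{BDRRS,BCFHHR}. For larger $D$ we index scales by volume, as in measured descent \cite{KLMN}. The growing ball crosses one of $O(N/D)$ volume thresholds. For a fixed threshold, well-separated scales occupy disjoint parts of the graph, so they can share trees. The total is about $D_0+N/\sqrt{D_0}$, and we take $D_0\approx N^{2/3}$.

\section{Preliminaries}
Graphs are unweighted unless stated otherwise; weights are handled in Appendix~\ref{app:weights}. From now on $n$ is an upper bound on the number of vertices, and exceeds a large absolute constant. We fix an integer $s$ with
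\[
\log^{10}n\le s\le n,
\]
and put $h=\lceil3\log n\rceil$, where $\log$ has base $2$. In particular, every quantity of size $O(\log^9n)$ is at most $s$. We write $d$ for the distance in the graph at hand and $B(v,r)$ for a closed ball.

A \emph{cluster} is a vertex set $C$ such that $G[C]$ is connected. Its \emph{diameter} is that of $G[C]$. Two disjoint clusters are \emph{adjacent} if an edge joins them. A partition is \emph{$\Delta$-bounded} if its parts are clusters of diameter at most $\Delta$.

We use the following consequence of the Lov\'asz Local Lemma \cite{AS}. Consider finitely many events determined by independent variables, and give each event $A$ a weight $x_A\in[0,1)$. Suppose that for every $A$ we have $\Pr[A]\le x_A/2$, and the events sharing a variable with $A$ have total weight at most $1/2$. Then with positive probability no event occurs.

\begin{definition}
A ball $B(x,r)$ is a \emph{$(\Delta,D)$-ball} if $r\le\Delta$ and $|B(x,s^3\Delta)|\le s^D|B(x,r)|$.
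\end{definition}

Throughout, $\Delta\ge1$ and $2\le D\le\log^2n$ are integers.

\begin{lemma}[Packing]\label{lem:pack}
Let $\cB$ be a family of $(\Delta,D)$-balls with union $W$. There is a set $Y\subseteq W$ such that:
\begin{enumerate}
\item every ball of radius $s^3\Delta/4$ in $G$ contains at most $s^D$ vertices of $Y$;
\item for every $B\in\cB$, some $y\in Y$ is within distance $3\Delta$ in $G[W]$ of all vertices of $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y$ be the set of centers of a maximal disjoint subfamily. Every $B\in\cB$ meets a chosen ball, which gives the second assertion. Among the chosen balls with center in $B(v,s^3\Delta/4)$, let $B_0$ have the fewest vertices, and let $y$ be its center. All these balls are disjoint and lie in $B(y,s^3\Delta)$, which has at most $s^D|B_0|$ vertices. So there are at most $s^D$ of them.
\end{proof}

\subsection{Random start times}
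Given a set $Z$ of vertices, integer \emph{start times} $t_z$ for $z\in Z$, and a tolerance $\theta$, define
\[
f_z(v)=t_z+d(z,v),\qquad f(v)=\min_{z\in Z}f_z(v),\qquad
\nu(v)=|\{z\in Z: f_z(v)\le f(v)+\theta\}|.
\]
The set $Z$ will always meet every component. The function $f$ changes by at most $1$ along an edge. The next lemma is the standard analysis of exponential shifts \cite{MPX,MPVX}.

\begin{lemma}\label{lem:shift}
Let $\theta\ge1$ and $1\le q\le n$ be integers, and let $\Lambda=\lceil16q\theta\ln n\rceil$. There is a distribution on $\{0,\dots,\Lambda\}$ such that, in any graph, independent start times from this distribution satisfy
\[
\Pr[\nu(v)>1]\le 1/q\qquad\text{and}\qquad \Pr[\nu(v)>h]\le 2n^{-3}\qquad\text{for every }v.
\]
\end{lemma}
\begin{proof}
Let $E_z$ be exponential with mean $4q\theta$, and put $t_z=\max(0,\lceil\Lambda-E_z\rceil)$. Except with probability $n^{-3}$, all $E_z$ are at most $\Lambda$. In that case $\nu(v)>m$ implies that the $m+1$ largest values of $E_z-d(z,v)$ lie within $\theta+1\le2\theta$ of each other.

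To bound the probability of this last event, condition on which $m$ values are largest and on all the other values. The top $m$ values are then independent. By memorylessness, each is within $2\theta$ of the $(m+1)$st with probability at most $1-e^{-1/(2q)}\le1/(2q)$. Hence $\Pr[\nu(v)>m]\le(2q)^{-m}+n^{-3}$. Take $m=1$ and $m=h$.
\end{proof}

If $Z$ contains all vertices, then $f\le\Lambda$. In this case $\nu(v)$ is determined by the graph and the start times within distance $2\Lambda$ of $v$.

\section{Warm-up: covering the edges}
\begin{theorem}\label{thm:edges}
Let $H$ be a graph in which every ball of radius $s^2$ has at most $s^D$ vertices. There are $O(\sqrt{D\log D})$ families, each consisting of disjoint clusters of diameter $O(s\log n)$, such that every edge has both endpoints in one cluster of some family.
\end{theorem}

We need two lemmas. The first is a local version of the strong-diameter network decomposition of Elkin and Neiman \cite{EN}.

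\begin{lemma}\label{lem:hubs}
The vertices of $H$ can be colored with $1,\dots,D+1$, and each color class partitioned into clusters of diameter $O(s\log n)$, called \emph{hubs}, so that the following holds. If $U_c$ is the set of vertices of color at least $c$, then distinct hubs of color $c$ are at distance more than $4$ in $H[U_c]$.
\end{lemma}
\begin{proof}
Start with $U_1=V(H)$. In round $c$, apply Lemma~\ref{lem:shift} to $H[U_c]$ with $Z=U_c$, $\theta=8$, $q=s$ and fresh start times. Thus $\Lambda=O(s\log n)$. Give color $c$ to the vertices with $\nu(v)=1$, and group them into hubs by the unique $z$ minimizing $f_z(v)$. The remaining vertices form $U_{c+1}$.

Suppose that $v$ is in the hub of $z$. Along a shortest path from $v$ to $z$ in $H[U_c]$, the value $f_z$ drops by $1$ at each step, and every other $f_{z'}$ drops by at most $1$. So the whole path is in the hub, and it has length at most $f(v)\le\Lambda$. If $u$ is in the hub of $z'$ and within distance $4$ of $v$ in $H[U_c]$, then $f_{z'}(v)\le f(u)+4\le f(v)+8$. Hence $z'=z$.

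It remains to ensure that every vertex is colored. The event $v\in U_{D+2}$ has probability at most $s^{-D-1}$. It depends only on start times within distance $2\Lambda(D+1)\le s^2/2$ of $v$ in $H$. It therefore shares variables with at most $s^D$ such events. The Local Lemma applies with weights $1/(4s^D)$.
\end{proof}

The second lemma distributes the colors among few families. We call the index of a family a \emph{slot}.

\begin{lemma}\label{lem:slots}
A set of $m\ge2$ colors can be partitioned into \emph{rows}, and each color $c$ given a nonempty list $S_c$ from a set of $K=O(\sqrt{m\log m})$ slots, so that:
\begin{enumerate}
\item the lists in any one row $R$ are disjoint; denote their union by $S(R)$;
\item for every row $R$ and every set $X$ of colors outside $R$ with at most one color per row, there are distinct slots $i_c\in S_c\setminus S(R)$, $c\in X$.
\end{enumerate}
\end{lemma}
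\begin{proof}
Let $L=\lceil4\log m\rceil+16$, $b=\lceil\sqrt{m/L}\rceil$ and $K=8bL$. Form at most $bL$ rows of at most $b$ colors each. Divide the slots into $L$ blocks of size $8b$. Independently for each row and each block, map the row into the block by a random injection. Let $S_c$ consist of the $L$ images of $c$.

If the second assertion fails, Hall's theorem gives a row $R$, a set $X$ as above of size $1\le t\le bL$, and a set $U$ of $t$ slots, with $S_c\subseteq U\cup S(R)$ for all $c\in X$. Fix $R,X,U$ and the lists of $R$. The lists of the colors in $X$ are independent. By the AM--GM inequality, each lies in $U\cup S(R)$ with probability at most $((t+bL)/K)^L\le4^{-L}$. There are at most $(m^2K)^t$ choices of $R,X,U$, and $m^2K\le8m^3L\le2^{2L-13}$. So the failure probability is at most $\sum_{t\ge1}2^{-13t}<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edges}]
Apply both lemmas, with $m=D+1$. Each vertex $v$ offers at most one color $\chi_i(v)$ in each slot $i$. Let $R$ be the row containing the color of $v$.
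\begin{itemize}
\item For every $c\in R$ and every $i\in S_c$, set $\chi_i(v)=c$.
\item From every other row that contains the color of a neighbor of $v$, select the smallest such color. For the selected colors $c$, take distinct slots $i_c\in S_c\setminus S(R)$ and set $\chi_{i_c}(v)=c$.
\end{itemize}
For a hub $A$ of color $c$ and a slot $i\in S_c$, consider the subgraph induced by $\{v\in U_c:\chi_i(v)=c\}$. It contains $A$. Let $A_i$ be the set of vertices within distance $2$ of $A$ in this subgraph. Then $A_i$ is a cluster of diameter $O(s\log n)$. The $i$th family consists of these clusters. They are disjoint: for hubs of different colors because $\chi_i(v)$ has only one value, and for hubs of the same color by Lemma~\ref{lem:hubs}.

Let $xy$ be an edge, where the color of $x$ is at most that of $y$, and let $R$ be the row containing the color of $x$. Let $c$ be the smallest color of $R$ that appears on a neighbor $p$ of $y$, and let $A$ be the hub of $p$. Since $x$ is such a neighbor, $x,y\in U_c$. By one of the two rules, $\chi_i(y)=c$ for some $i\in S_c$. By the first rule, $\chi_i(x)=c$. The walk $p,y,x$ shows that $x,y\in A_i$.
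\end{proof}

\section{Covering one distance scale}
\begin{theorem}\label{thm:scale}
Let $\cB$ be a family of $(\Delta,D)$-balls of $G$ with union $W$. There are $O(\sqrt{D\log D})$ forests in $G[W]$ such that any two vertices in a common ball of $\cB$ are at distance at most $s^2\Delta$ in one of the forests.
\end{theorem}

We reduce this to Theorem~\ref{thm:edges} by the following lemma, which makes no assumption on growth.

\begin{lemma}[Two partitions]\label{lem:wires}
Let $r\ge1$ be an integer, and let $Z$ be a set such that every vertex of $G$ is within distance $2r$ of $Z$. There are $O(r\log^4n)$-bounded partitions $\cP$ and $\cQ$ of $G$ such that:
\begin{enumerate}
\item every cluster of $\cP$ contains a vertex of $Z$;
\item any two vertices at distance at most $r$ lie in the same cluster of $\cQ$, or in equal or adjacent clusters of $\cP$.
\end{enumerate}
\end{lemma}
\begin{proof}
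Use Lemma~\ref{lem:shift} with $q=1$ and $\theta=4000rh^3$, so that $\Lambda\le4\theta h$. By a union bound, we can fix start times with $\nu(v)\le h$ for all $v$. Note that $f\le\Lambda+2r\le2\Lambda$.

\paragraph{Constructing $\cP$.}
Initially all vertices are \emph{free}. A vertex that joins a cluster is \emph{occupied} and stays in that cluster. Round $\tau=0,1,\dots$ has three steps.
\begin{enumerate}
\item Every free vertex with a neighbor occupied in an earlier round joins the cluster of one such neighbor, which becomes its \emph{parent}.
\item Every $z\in Z$ that is still free and has $t_z=\tau$ starts a new cluster, with \emph{center} $z$.
\item While two distinct non-adjacent clusters are joined by a path of at most $5r$ edges whose inner vertices are free, add these inner vertices to the cluster at which the path starts. Each takes its predecessor as its parent. The added vertices form a \emph{wire}.
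\end{enumerate}
A wire makes its two clusters adjacent, so each pair of clusters creates at most one wire. Call each wire, and each cluster center, a \emph{site}.

Let $\tau(v)$ be the round in which $v$ is occupied. We have $\tau(z)\le t_z$ for $z\in Z$, and $\tau$ changes by at most $1$ along an edge. Thus $\tau(v)\le f(v)$. Let $\cP$ be the final partition.

Consider the path of parents from $v$ to the center $z$ of its cluster. Let $\ell(v)$ be its length, and let $w(v)$ be the number of wire vertices on it. Along this path $\tau$ never increases, and it strictly decreases when leaving a vertex that is not in a wire. Therefore
\begin{equation}\label{eq:depth}
f_z(v)\le t_z+\ell(v)\le\tau(v)+w(v)\le f(v)+w(v).
\end{equation}

\begin{claim}\label{cl:sparse}
Throughout the process, $w(v)\le\theta/4$ for every occupied $v$, and every ball of radius $\theta/8$ meets at most $h^2$ sites.
\end{claim}
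\begin{proof}
Suppose that the bound on $w$ holds at some moment. If the cluster with center $z$ contains a vertex $v\in B(u,\theta/4)$, then \eqref{eq:depth} gives
\[
f_z(u)\le f_z(v)+\theta/4\le f(v)+\theta/2\le f(u)+\theta .
\]
So at most $\nu(u)\le h$ clusters meet $B(u,\theta/4)$. If a wire meets $B(u,\theta/8)$, then both of its clusters meet $B(u,\theta/4)$, as $5r\le\theta/8$. Hence at most $\binom h2+h\le h^2$ sites meet $B(u,\theta/8)$ at this moment.

By \eqref{eq:depth}, a path of parents has at most $2\Lambda+\theta/4+1\le9\theta h$ vertices. It is covered by $72h$ balls of radius $\theta/8$. So in fact
\[
w(v)\le72h\cdot h^2\cdot5r\le\theta/8
\]
for all occupied $v$. Steps 1 and 2 do not increase the maximum of $w$, and one new wire increases it by at most $5r\le\theta/8$. Thus $w\le\theta/4$ still holds after the next operation, and the claim follows by induction.
\end{proof}

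In particular, $\ell(v)=O(\theta h)$ for all $v$, so $\cP$ is $O(r\log^4n)$-bounded.

\paragraph{Constructing $\cQ$.}
Let $\cQ$ consist of the components of the subgraph induced by the vertices within distance $3r$ of a site, together with singletons for all other vertices. The $3r$-neighborhood of one site is a cluster of diameter at most $11r$. If a component contained more than $h^2$ sites, then the neighborhoods of some $h^2+1$ of them would have a connected union. That union would have diameter at most $12r(h^2+1)\le\theta/8$, contradicting Claim~\ref{cl:sparse}. So $\cQ$ is $12rh^2$-bounded.

\paragraph{Nearby pairs.}
Let $\pi$ be a path of length at most $r$ from $x$ to $y$. If $x$ is within distance $2r$ of a site, then $\pi$ lies in one cluster of $\cQ$. Otherwise, no vertex within distance $r$ of $x$ or $y$ belongs to a site.

Let $\tau_0$ be the minimum of $\tau$ on $\pi$, so that $\tau(x),\tau(y)\le\tau_0+r$. Follow parents from $x$. As long as we are within distance $r$ of $x$, the current vertex has a parent that was occupied in an earlier round. Hence within $r+1$ steps we reach a first vertex $x'$ with $\tau(x')<\tau_0$. Define $y'$ in the same way.

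The walk from $x'$ to $x$, along $\pi$, and on to $y'$ has at most $3r+2\le5r$ edges. All its inner vertices were free at the end of round $\tau_0-1$. Step 3 of that round had terminated, so the clusters of $x'$ and $y'$ were equal or adjacent. These are the clusters of $x$ and $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
Take $Y$ from Lemma~\ref{lem:pack}, and apply Lemma~\ref{lem:wires} to $G[W]$ with $Z=Y$ and $r=2\Delta$. Let $H$ be the graph obtained from $G[W]$ by contracting the clusters of $\cP$. The clusters in a ball of radius $s^2$ in $H$ lie in a ball of $G$ of radius $O(s^2\Delta\log^4n)\le s^3\Delta/4$. Each contains a vertex of $Y$, so there are at most $s^D$ of them.

Apply Theorem~\ref{thm:edges} to $H$ and undo the contractions. This gives $O(\sqrt{D\log D})$ families of disjoint clusters of $G[W]$, of diameter $O(s\Delta\log^5n)\le s^2\Delta/2$. Add $\cP$ and $\cQ$ as two more families. Two vertices in a ball of $\cB$ are at distance at most $r$ in $G[W]$, so they share a cluster in some family. Taking a breadth-first search tree in each cluster turns each family into a forest, as required.
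\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:one}]
If $k$ or $n$ is bounded by a constant, any spanning tree suffices. Otherwise let $D=\min(\lfloor ck^2/\log k\rfloor,\lceil\log n\rceil)$ for a small constant $c>0$, and let $s=\lceil\max(n^{1/D},\log^{10}n)\rceil$. Every ball of radius $r$ is an $(r,D)$-ball. Theorem~\ref{thm:scale} gives at most $k$ forests, which we extend to spanning trees.
\end{proof}

\section{Covering all scales of slow growth}
From now on $G=(V,E)$ is connected, and $\Delta_j=s^{3j}$.

\begin{theorem}\label{thm:slow}
There are $D+1$ spanning trees of $G$ with the following property. For every $j\ge1$ and every $(\Delta_{j-1},D)$-ball $B$, one of the trees $T$ has $d_T(x,y)\le3s^4\Delta_j$ for all $x,y\in B$.
\end{theorem}

\begin{definition}
Let $J$ be the least integer with $\Delta_J\ge n$. A \emph{hierarchy} is a sequence of partitions $\cP_0,\dots,\cP_J$, each coarsening the previous one, where $\cP_0$ consists of singletons and $\cP_J=\{V\}$. We require that $\cP_j$ is $\Delta_j$-bounded, and that every path with at most $\Delta_j$ edges meets at most $s^3$ clusters of $\cP_j$.
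\end{definition}

For $j\ge J$, Theorem~\ref{thm:slow} holds in any spanning tree. For $j<J$, it follows by combining Lemmas~\ref{lem:hier} and~\ref{lem:tree} below.

\subsection{Constructing hierarchies}
The next lemma is the cluster aggregation theorem of Busch et al.\ \cite{BCFHHR}, adapted to start times. We include a short proof based on their expansion process.

\begin{lemma}\label{lem:agg}
Let $\cP$ be a $\Delta$-bounded partition, and fix start times for $Z=V$. There is a coarsening of $\cP$ in which every part $C$ has a center $z\in C$ with
\[
t_z+d_{G[C]}(z,v)\le f(v)+O(\Delta\log n)\qquad\text{for all }v\in C.
\]
\end{lemma}
\begin{proof}
Call $z$ a \emph{root} if $f(z)=t_z$. Every other vertex has a neighbor at which $f$ is smaller by $1$. For each $v$, fix a path from $v$ to a root along which $f$ drops by $1$ at each step.

Assign every cluster of $\cP$ that contains a root to one of its roots. Let $C_z$ be the union of the clusters currently assigned to $z$. To \emph{expand} $z$, consider all unassigned $v$ for which the first assigned vertex on the path of $v$ lies in $C_z$. Simultaneously assign to $z$ all clusters that meet these paths before that vertex.

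Let $e_z$ be the maximum of $t_z+d_{G[C_z]}(z,v)-f(v)$ over $v\in C_z$. Initially $e_z\le2\Delta$. In an expansion, the vertices of the added path segments obey the old bound, since $f$ drops by $1$ at each step. Every other new vertex is within distance $\Delta$ of one of them, inside its cluster. So $e_z$ grows by at most $2\Delta$ when $z$ is expanded, and is otherwise unchanged.

Expand a uniformly random $z\in V$, independently, $\lceil3|V|\ln n\rceil$ times. In each step a given unassigned vertex becomes assigned with probability at least $1/|V|$. By a union bound and Chernoff's inequality, with positive probability all vertices get assigned and each $z$ is expanded $O(\log n)$ times.
\end{proof}

\begin{lemma}\label{lem:hier}
There are $D+1$ hierarchies such that for $1\le j<J$, every $(\Delta_{j-1},D)$-ball lies in a single level-$j$ cluster of one of them.
\end{lemma}
\begin{proof}
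We build level $j$ of all the hierarchies from level $j-1$. Put $\Delta=\Delta_{j-1}$, and apply Lemma~\ref{lem:pack} to the family of all $(\Delta,D)$-balls to obtain $Y$. Independently for each hierarchy, draw start times from Lemma~\ref{lem:shift} with $Z=V$, $\theta=s\Delta$ and $q=s$. Here $\Lambda=O(s^2\Delta\log n)$. Consider two kinds of bad events.
\begin{itemize}
\item For $y\in Y$, that $\nu(y)>1$ in every hierarchy. This has probability at most $s^{-D-1}$; give it weight $1/(4s^D)$.
\item For $v\in V$, that $\nu(v)>h$ in some hierarchy. This has probability at most $2(D+1)n^{-3}$; give it weight $1/(4n)$.
\end{itemize}
Events that share a variable belong to vertices at distance at most $4\Lambda\le s^3\Delta/4$. So each event shares variables with at most $s^D$ events of the first kind and $n$ of the second. By the Local Lemma we can avoid all of them.

In each hierarchy, obtain $\cP_j$ from $\cP_{j-1}$ by Lemma~\ref{lem:agg}. The additive error is at most $\theta/2$, so the new clusters have diameter at most $2\Lambda+\theta\le\Delta_j$. If the cluster with center $z$ meets $B(v,\theta/4)$, then $f_z(v)\le f(v)+\theta$. Thus this ball meets at most $\nu(v)$ clusters.

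A path with at most $\Delta_j$ edges is covered by $5s^2$ such balls, so it meets at most $5s^2h\le s^3$ clusters. Finally, every $(\Delta,D)$-ball is contained in $B(y,3\Delta)\subseteq B(y,\theta/4)$ for some $y\in Y$, and $\nu(y)=1$ in some hierarchy.
\end{proof}

\subsection{From a hierarchy to a spanning tree}
To prevent stretch from accumulating over the levels, we lay out long paths from the top down, following \cite{BDRRS}; see also \cite{CCLST}.

\begin{lemma}\label{lem:tree}
For every hierarchy there is a spanning tree $T$ such that $d_T(x,y)\le3s^4\Delta_j$ whenever $x,y$ share a cluster of $\cP_j$.
\end{lemma}
\begin{proof}
We process the levels $j=J,\dots,1$, adding to $T$ vertex-disjoint paths called \emph{highways}. We begin with one highway consisting of a single vertex. Let $M_j$ be the set of highway vertices before level $j$ is processed, and let $M_0$ be the final set. We maintain the following invariant: for every $C\in\cP_j$, the set $M_j\cap C$ is nonempty and lies on one highway, which is a shortest path in $G[W]$ for some $W\supseteq C$.

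To process $C\in\cP_j$, form the adjacency graph of the clusters of $\cP_{j-1}$ inside $C$. A shortest path in $G[C]$ splits into at most $s^3$ paths of length at most $\Delta_{j-1}$, so this graph has diameter less than $s^6$. Call the clusters that meet $M_j$ \emph{sources}. Take a breadth-first search forest from the sources, delete the sources, and decompose the rest into heavy paths. (A heavy path always continues to a child with the most descendants.) The route from any cluster to its source meets at most $1+\log n$ heavy paths.

Let $K_1,\dots,K_m$ be a heavy path, in order of increasing depth, and let $K_0$ be the parent of $K_1$. Choose an edge $uw$ with $u\in K_0$ and $w\in K_1$. Add $uw$ to $T$, and add as a highway a shortest path in $G[K_1\cup\dots\cup K_m]$ from $w$ to a vertex of $K_m$. Clusters whose depths differ by more than $1$ are not adjacent, so this highway meets every $K_i$, $1\le i\le m$. The invariant is therefore preserved. The highway has at most $m(\Delta_{j-1}+1)\le2s^3\Delta_j$ vertices.

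We claim that, in the final graph $T$, every $v\in C\in\cP_j$ is within distance $s^4\Delta_j$ of $M_j\cap C$. This is clear for $j=0$, since $M_0=V$. For $j\ge1$, first walk from $v$ to a vertex of $M_{j-1}$ in its level-$(j-1)$ cluster. By induction this costs at most $s^4\Delta_{j-1}=s\Delta_j$. If the cluster is a source, we have reached $M_j\cap C$. Otherwise follow its highway to $w$, cross to $u$, and repeat. The total length is at most $(2+\log n)(s+2s^3)\Delta_j\le s^4\Delta_j$, proving the claim.

For $j=J$ the claim shows that $T$ is connected. We added one edge for each highway vertex other than the first, so $T$ is a spanning tree. By the invariant, two vertices of $M_j\cap C$ are at distance at most $\Delta_j$ along their highway. The lemma follows.
\end{proof}

\section{Covering all pairs}
\begin{theorem}\label{thm:all}
Let $N=\max(2,\lceil\log_sn\rceil)$. Every connected unweighted graph with at most $n$ vertices has a spanning tree cover with $O((N^2\log N)^{1/3})$ trees and stretch $3s^{11}$.
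\end{theorem}
\begin{proof}
Put $D_0=\lceil(N^2\log N)^{1/3}\rceil$, and include the $D_0+1$ trees of Theorem~\ref{thm:slow}.

Consider a pair $x,y$ at distance $\delta\ge1$. Let $j$ be the least integer with $s\delta\le\Delta_{j-1}$. Then $\delta>s^{3j-7}$, that is, $\Delta_j<s^7\delta$. For $0\le t\le\lceil\log N\rceil$, define
\[
r_t=2^t\delta\le\Delta_{j-1},\qquad g_t=\log_s\frac{|B(x,\Delta_j)|}{|B(x,r_t)|}\le N .
\]
If some $g_t\le D_0$, then $B(x,r_t)$ is a $(\Delta_{j-1},D_0)$-ball containing $y$. The pair is then served with length at most $3s^4\Delta_j\le3s^{11}\delta$.

\paragraph{Classifying the remaining pairs.}
Suppose that all $g_t$ exceed $D_0$. They cannot halve at every step, so there is a $t$ with $g_{t+1}\ge g_t/2$. Choose $D=2^iD_0$, with $i\ge1$, such that $D/2<g_t\le D$. Then $D\le2N\le\log^2n$, and $B(x,r_t)$ is a $(\Delta_{j-1},D)$-ball containing $y$. Since $g_{t+1}>D/4$, there is an integer $1\le m\le4N/D$ with
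\begin{equation}\label{eq:cross}
|B(x,2r_t)|<s^{mD/4}\le|B(x,\Delta_j)|.
\end{equation}
Put the ball $B(x,r_t)$ into a family $\cB_{D,m,j}$. After doing so for all remaining pairs, let $W_{D,m,j}$ be the union of this family. Theorem~\ref{thm:scale} gives $O(\sqrt{D\log D})$ forests in $G[W_{D,m,j}]$. They serve each pair assigned to the family with length at most $s^2\Delta_{j-1}\le s^6\delta$.

\paragraph{Sharing trees between scales.}
Fix values $D,m$ that occur, and let $\rho(v)$ be the least integer with $|B(v,\rho(v))|\ge s^{mD/4}$. Comparing balls shows that $|\rho(u)-\rho(v)|\le d(u,v)$. For a ball $B(x,r_t)\in\cB_{D,m,j}$, inequality \eqref{eq:cross} says that $2r_t<\rho(x)\le\Delta_j$. So every $v$ in this ball satisfies
\[
s^{3j-7}<r_t<\rho(v)\le2\Delta_j<s^{3j+2}.
\]
Consequently $W_{D,m,j}$ and $W_{D,m,j'}$ are disjoint whenever $|j-j'|\ge3$.

For each residue of $j$ modulo $3$ and each index $l$, take the union of the $l$th forests over all $j$ with that residue. This is a forest, and we extend it to a spanning tree. The number of trees added is at most
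\[
\sum_{D=2^iD_0,\ i\ge1}3\cdot\frac{4N}{D}\cdot O\big(\sqrt{D\log D}\big)
=O\Big(N\sqrt{\tfrac{\log D_0}{D_0}}\Big)=O(D_0).\qedhere
\]
\end{proof}

\begin{proof}[Completing the proof of Theorem~\ref{thm:main}]
If $k$ or $n$ is bounded by a constant, a minimum spanning tree suffices for large $C$. Otherwise put $\bar n=n^4$ and $N_k=\lfloor ck^{3/2}/\sqrt{\log k}\rfloor\ge2$, where $c>0$ is a small constant. Let $s=\lceil\max(\bar n^{1/N_k},\log^{10}\bar n)\rceil$. By Theorem~\ref{thm:all}, every connected unweighted graph with at most $\bar n$ vertices has a cover with at most $k/2$ spanning trees and stretch $3s^{11}$. Lemma~\ref{lem:weights} then gives a cover of the weighted graph with at most $k$ spanning trees and stretch $6s^{11}+1$, which is within the stated bound.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ACEFN} I. Abraham, S. Chechik, M. Elkin, A. Filtser, O. Neiman. Ramsey spanning trees and their applications. SODA 2018.
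\bibitem{AS} N. Alon, J. Spencer. \emph{The Probabilistic Method}, Chapter 5. Wiley.
\bibitem{ADMSS} S. Arya, G. Das, D. Mount, J. Salowe, M. Smid. Euclidean spanners: short, thin, and lanky. STOC 1995.
\bibitem{BFN} Y. Bartal, O. N. Fandina, O. Neiman. Covering metric spaces by few trees. \emph{JCSS}, 2022. arXiv:1905.07559.
\bibitem{BCFHHR} C. Busch, D. Q. Chen, A. Filtser, D. Hathcock, D. E. Hershkowitz, R. Rajaraman. One tree to rule them all: poly-logarithmic universal Steiner tree. FOCS 2023.
\bibitem{BDRRS} C. Busch, C. Dutta, J. Radhakrishnan, R. Rajaraman, S. Srinivasagopalan. Split and join: strong partitions and universal Steiner trees for graphs. FOCS 2012.
\bibitem{CCLMST} H.-C. Chang, J. Conroy, H. Le, L. Milenkovi\'c, S. Solomon, C. Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. SODA 2024.
\bibitem{CCLST} H.-C. Chang, J. Conroy, H. Le, S. Solomon, C. Than. Light tree covers, routing, and path-reporting oracles via spanning tree covers in doubling graphs. arXiv:2503.22669.
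\bibitem{CHTX} Y. Chen, S. Huang, Z. Tan, H. Xu. Improved lower bounds on tree covers. arXiv:2607.27264.
\bibitem{CTX} Y. Chen, Z. Tan, H. Xu. Lower bounds on tree covers. arXiv:2508.10376.
\bibitem{EN} M. Elkin, O. Neiman. Distributed strong diameter network decomposition. PODC 2016.
\bibitem{ES} M. Elkin, I. Shabat. Near-optimal almost-Ramsey spanning tree covers, via layered clusterings. arXiv:2612.01837.
\bibitem{KLMS} O. Kahalon, H. Le, L. Milenkovi\'c, S. Solomon. Can't see the forest for the trees: navigating metric spaces by bounded hop-diameter spanners. arXiv:2107.14221.
\bibitem{KLMN} R. Krauthgamer, J. R. Lee, M. Mendel, A. Naor. Measured descent: a new embedding method for finite metrics. \emph{GAFA}, 2005.
\bibitem{LMS} H. Le, L. Milenkovi\'c, S. Solomon. Sparse Euclidean spanners with tiny diameter: a tight lower bound. SoCG 2022.
\bibitem{MPVX} G. Miller, R. Peng, A. Vladu, S. C. Xu. Improved parallel algorithms for spanners and hopsets. SPAA 2015.
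\bibitem{MPX} G. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
\bibitem{PW} D. Peleg, A. Wool. Crumbling walls: a class of practical and efficient quorum systems. \emph{Distributed Computing}, 1997.
\bibitem{PPT} A. Petruschka, N. Petruschka, E. Tzalik. Almost tight bounds for tree covers. arXiv:2611.36129.
\end{thebibliography}

\appendix
\section{Removing the weights}\label{app:weights}
We use the standard method of contracting light edges and rounding the others.

\begin{lemma}\label{lem:weights}
Suppose that every connected unweighted graph with at most $n^4$ vertices has a cover with $K$ spanning trees and stretch $\sigma$. Then every connected weighted graph on $n\ge2$ vertices has a cover with $2K$ spanning trees and stretch $2\sigma+1$.
\end{lemma}
\begin{proof}
For each integer $i$, delete the edges of weight greater than $n^{i+1}$ and contract those of weight at most $n^{i-1}$. Discard loops, and keep only the lightest of any parallel edges. Replace each remaining edge of weight $w$ by a path with $\lceil w/n^{i-1}\rceil\le n^2$ edges. The resulting unweighted graph $G_i$ has at most $n^4$ vertices.

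Cover each component of $G_i$, obtaining $K$ spanning forests. Let $F_{i,l}$ be the set of edges of $G$ whose entire path is in the $l$th forest. For a fixed parity of $i$, the intervals $(n^{i-1},n^{i+1}]$ partition the positive reals. By induction on $i$, the union of $F_{i',l}$ over $i'\le i$ of the same parity is a maximal forest among the edges of weight at most $n^{i+1}$. So each parity and each $l$ give a spanning tree of $G$.

Let $\delta=d_G(x,y)\in(n^i,n^{i+1}]$. The images of $x$ and $y$ in $G_i$ are at distance at most $2\delta/n^{i-1}$. Hence, for some $l$, the corresponding tree path consists of edges of $F_{i,l}$ of total weight at most $2\sigma\delta$, and fewer than $n$ edges of weight at most $n^{i-1}$. Its weight is at most $(2\sigma+1)\delta$.
\end{proof}

\section{The lower bound for one scale}\label{app:lower}
Let $m=4k^2$, and let $G$ have vertex set $\{0,\dots,L\}^m$, with an edge between vertices at $\ell_\infty$-distance $1$. Thus $n=(L+1)^m$. Suppose that the endpoints of every edge are at distance at most $\sigma$ in one of $k$ spanning trees, where $\sigma$ is an integer. We show that $\sigma\ge L/4$.

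Root each tree. For $e\in\{0,\sigma\}$, group its vertices by the value of $\lfloor(\mathrm{depth}+e)/(2\sigma)\rfloor$, and split each group into its components in the tree. Each part has diameter at most $4\sigma$. A tree path of length at most $\sigma$ lies in one part for at least one value of $e$. So we have $2k$ partitions, and the endpoints of every edge of $G$ share a part in one of them.

For each part $C$, let $w_C:[0,L]^m\to[0,1]$ extend the indicator of $C$ multilinearly to each unit cube. Then $\sum_Cw_C=2k$. The vertices of a unit cube are pairwise adjacent, so the $2k$ parts containing any one of them cover them all. Hence the closed sets $\{w_C\ge1/(2k)\}$ cover $[0,L]^m$, and no point lies in more than $4k^2=m$ of them.

Lebesgue's covering theorem states that if no member of a finite closed cover of the $m$-cube meets two opposite facets, then some point lies in $m+1$ members. Therefore some $w_C$ is positive at points of two opposite facets. Then $C$ has vertices on both facets, and $4\sigma\ge L$. This proves the lower bound in Theorem~\ref{thm:one}. \qed

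\end{document}
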